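\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Int}{\operatorname{int}}

\title{Finitely presented expansive flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-wandering expansive flow on a closed connected manifold of dimension at most five is a factor of a suspension of an irreducible subshift of finite type. Its periodic orbits are therefore dense and grow at the rate of the entropy. In particular, non-wandering expansive homeomorphisms of closed $4$-manifolds have Markov partitions. No smoothness or shadowing is assumed. The main step is valid in every dimension: an expansive flow on a closed manifold is finitely presented as soon as its stable and unstable sets have complementary topological dimensions. Without such hypotheses the picture fails, since every minimal expansive flow occurs as an isolated piece of the non-wandering set of a smooth expansive flow on a fixed closed manifold.
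\end{abstract}
\maketitle

\section{Introduction}

Much of hyperbolic dynamics rests on two topological properties, expansiveness and shadowing. Together they give a symbolic coding, the density of periodic orbits in the non-wandering set, and the equality between entropy and the growth rate of periodic orbits. Expansiveness alone gives none of this, as minimal subshifts show.

On a manifold, one may hope that the topology of the space does the work of shadowing. This happens in the lowest dimensions. Expansive homeomorphisms of surfaces are Anosov or pseudo-Anosov \cite{Hi,Le}, and expansive flows on $3$-manifolds have the same local structure \cite{IM,Pa}. Two obstacles appear beyond that range:
\begin{enumerate}
\item Stable and unstable continua can miss each other, as in the example of Franks and Robinson \cite{FR}. The separation arguments of plane topology are lost.
\item Local stable sets need not be manifolds, or even locally connected \cite{Ar}.
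\end{enumerate}
In this work we replace the study of the shape of these sets by the study of their topological dimension.

Let $\phi$ be a continuous flow on a compact metric space $(X,d)$, and let $Rep$ be the set of increasing homeomorphisms of $\R$ fixing $0$.

\begin{definition}[\cite{BW}]
The flow is \emph{expansive} if to each $\tau>0$ there corresponds $e>0$ with this property: whenever $h\in Rep$ and $d(\phi_t(x),\phi_{h(t)}(y))\le e$ for all $t$, we have $y\in\phi_{[-\tau,\tau]}(x)$.
\end{definition}

All our flows are regular, that is, have no fixed points. For expansive flows on manifolds of positive dimension this is automatic. Manifolds are topological unless stated otherwise. A flow is \emph{non-wandering} if all its points are.

\begin{definition}[cf.\ \cite{Fr}]
An expansive flow is \emph{finitely presented} if it is a factor of the suspension of a subshift of finite type under a positive continuous roof function.
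\end{definition}

Our starting point is the following extension to flows of a theorem of Ma\~n\'e \cite{Ma}, which completes work of Keynes and Sears \cite{KS}.

\begin{theorem}[\cite{AR}]\label{thmAR}
Every minimal expansive flow is a suspension of a minimal subshift. If $\dim X>1$, every expansive flow on $X$ has infinitely many minimal sets.
\end{theorem}

Artigue and Rego point out that the corresponding problem for periodic orbits is a long-standing one; see also \cite{Po} for homeomorphisms of manifolds. In higher dimensions, the main structure theorem takes an abundance of periodic points as its hypothesis.

\begin{theorem}[\cite{ABP}]
An expansive homeomorphism of a closed manifold with dense topologically hyperbolic periodic points has a local product structure on an open dense set.
\end{theorem}

For $3$-manifolds this is due to Vieitez, who showed that such a map is conjugate to a toral automorphism \cite{V1}. Using Pesin theory, he reached the same conclusion for non-wandering expansive $C^{1+\theta}$ diffeomorphisms of $3$-manifolds \cite{V2}. One is led to ask:

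\vspace{0.1in}
\textit{\textbf{Question:} Must a non-wandering expansive flow on a closed manifold have dense periodic orbits and a symbolic coding of finite type?}
\vspace{0.1in}

Our first result says that it must, up to dimension five. Write $\nu(T)$ for the number of periodic orbits of period at most $T$.

\begin{mainthm}\label{low}
Let $\phi$ be a non-wandering expansive flow on a closed connected manifold of dimension at most five. Then $\phi$ is a factor of a suspension of an irreducible subshift of finite type. Moreover:
\begin{enumerate}
\item $\phi$ is transitive and its periodic orbits are dense;
\item $\lim_{T\to\infty}\frac1T\log\nu(T)=h_{top}(\phi)$;
\item $\phi$ has a local product structure on an open dense set.
\end{enumerate}
\end{mainthm}

A \emph{local product structure} at $x$ means here that an open cross-section through $x$ is homeomorphic to a product $S\times U$, whose slices are the local stable and unstable sets in the section. We do not assert that $S$ and $U$ are Euclidean.

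\begin{corollary}\label{homeo}
A non-wandering expansive homeomorphism of a closed connected manifold of dimension at most four is a factor of an irreducible subshift of finite type. It has dense periodic points, Markov partitions, a rational zeta function and a unique measure of maximal entropy.
\end{corollary}

Theorem \ref{low} comes from two results that hold in every dimension and need no recurrence. Call a compact set $C$ \emph{transverse} if $(t,y)\mapsto\phi_t(y)$ is injective on $[-t_0,t_0]\times C$ for some $t_0>0$. Put
\[
W^s_r(x)=\{y:\exists h\in Rep \text{ with } d(\phi_t(x),\phi_{h(t)}(y))\le r\text{ for all }t\ge0\}.
\]

\begin{definition}
The \emph{stable dimension} $s(\phi)$ is the limit, as $r\to0$, of the largest topological dimension of a transverse set contained in some $W^s_r(x)$. The \emph{unstable dimension} $u(\phi)$ is the stable dimension of the reversed flow.
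\end{definition}

\begin{mainthm}\label{crit}
Every expansive flow satisfies $s(\phi)+u(\phi)\ge\dim X-1$. If $X$ is a closed manifold and equality holds, then $\phi$ is finitely presented.
\end{mainthm}

This is a topological counterpart of Ma\~n\'e's theorem that a quasi-Anosov diffeomorphism of constant index is Anosov \cite{MaQ}. Pseudo-Anosov flows show that the conclusion cannot be improved to shadowing. When the inequality is strict, a large finitely presented subsystem remains. Recall that manifolds and finite polyhedra are Euclidean neighborhood retracts (ENRs).

\begin{mainthm}\label{half}
Let $\phi$ be an expansive flow on a compact ENR $X$. There is a compact invariant set $\Lambda_0$, on which $\phi$ is a factor of a suspension of an irreducible subshift of finite type, with
\[
\dim\Lambda_0\ge\max\{s(\phi),u(\phi)\}+1\ge\tfrac12(\dim X+1).
\]
In particular, the closure of the periodic orbits has more than half the dimension of $X$.
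\end{mainthm}

The proofs combine two ideas. First, Conley indices along pseudo-orbits, taken over a finite field, define a finite graph whose paths are all shadowed. This is close in spirit to the indices of Szymczak \cite{Sz} and the index systems of Richeson and Wiseman \cite{RW}. The difficulty is to show that these indices do not vanish. For this we prove that cohomology in degree $u(\phi)$ is carried by pieces of bounded complexity at every dynamical scale. The tool is a deformation in the manner of Federer and Fleming \cite{FF}; compare also the dimension theory of self-similar spaces in \cite{BL}.

Our last result shows that Theorem \ref{low} has no analogue for the non-wandering set of a general expansive flow on a manifold. As in \cite{Ar}, the examples use the spare room in the wandering set of the Franks--Robinson map.

\begin{mainthm}\label{plug}
There is a closed $10$-manifold $X$ such that every minimal expansive flow is orbit equivalent to the restriction of a $C^\infty$ expansive flow on $X$ to an open and closed subset of its non-wandering set. For some of these flows, the periodic orbits are not dense in the non-wandering set and grow at a rate smaller than the entropy.
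\end{mainthm}

In dimension six and higher, we answer the Question only when equality holds in Theorem \ref{crit} or the flow has codimension one; see Theorem \ref{general}.

Section \ref{SecPre} sets up cross-sections and itineraries. Section \ref{SecDim} contains the deformation theorem, and Section \ref{SecGraph} constructs the graph. Theorems \ref{crit}, \ref{half}, \ref{low} and \ref{plug} are proved in Sections \ref{SecB}, \ref{SecC}, \ref{SecA} and \ref{SecD}, respectively.

\section{Preliminaries}\label{SecPre}

In this section and the next, $\phi$ is an expansive flow on an arbitrary compact metric space $X$. By \cite{KS}, $X$ has finite dimension. We write
\[
n=\dim X-1,\qquad s=s(\phi),\qquad u=u(\phi).
\]

We denote by $H_c^*$ \v Cech cohomology with compact supports and coefficients in $\Z$ or $\F_p$; see \cite{Br}. Classes can be restricted to closed subsets and extended by zero from open subsets, and these operations commute. We use the countable sum theorem and the following facts about finite-dimensional compact metric spaces $A,B$ \cite{HW,Hur,Br}.
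\begin{itemize}
\item[(D1)] $\dim A$ is the largest $j$ with $H^j_c(V;\Z)\ne0$ for some open $V\subset A$. In higher degrees these groups vanish for all coefficients.
\item[(D2)] If $\dim A\le j$, every map $A\to\R^{j+1}$ is a uniform limit of maps omitting $0$.
\item[(D3)] If $\dim B\ge1$, then $\dim(A\times B)\ge\dim A+1$, with equality when $B$ is an interval.
\item[(D4)] A $j$-dimensional subset of a $j$-manifold has non-empty interior. A closed set separating a connected $j$-manifold has dimension at least $j-1$.
\end{itemize}

By \cite[Lemma 2.4]{KS}, there are a locally compact $\Sigma\subset X$, a compact $K_0\subset\Sigma$ and numbers $0<2\tau\le L$ with two properties. The map $(t,y)\mapsto\phi_t(y)$ is an open embedding of $(-\tau,\tau)\times\Sigma$, and every segment $\phi_{(0,L]}(x)$ meets $K_0$. Distinct visits of an orbit to $\Sigma$ are then at least $2\tau$ apart in time.

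Fix a compact neighborhood $K$ of $K_0$ and a compact neighborhood $K'$ of $K$, both in $\Sigma$. By (D3), $\dim K=n$. The \emph{holonomy} $h_t$ is defined by $h_t(y)=\phi_{t'}(y)$ whenever $y,\phi_{t'}(y)\in\Sigma$ and $|t-t'|<\tau$. It is a homeomorphism between open subsets of $\Sigma$.

\begin{definition}
A \emph{passage} is a finite or infinite sequence of points $y_k\in K'$, together with \emph{flight times} $t_k\in(0,2L]$ such that $y_{k+1}=\phi_{t_k}(y_k)$. Its \emph{duration} is the sum of its flight times. Two passages are \emph{$\eta$-close} if corresponding points, and corresponding flight times, differ by at most $\eta$.
\end{definition}

Let $e$ be an expansiveness constant for $\tau$. Fix $c_0\in(0,\tau)$ so that $c_0$-close passages trace orbit segments that stay within $e/2$ of each other after piecewise linear reparametrization. Write $y\sim^+y'$ if $y,y'$ are the initial points of $c_0$-close passages indexed by $[0,\infty)$. Write $y\sim^-y'$ if they are the final points of $c_0$-close passages indexed by $(-\infty,0]$.

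\begin{lemma}\label{exp}
\begin{enumerate}
\item If $y\sim^+z\sim^+y'$ and $y\sim^-z'\sim^-y'$, then $y=y'$.
\item For each $\eta>0$ there are $N(\eta)$ and $\theta(\eta)>0$ such that $c_0$-close passages indexed by $[a,b]$ are $\eta$-close on $[a+N(\eta),b-N(\eta)]$. We may replace $a+N(\eta)$ by $a$ if $d(y_a,y'_a)\le\theta(\eta)$, and $b-N(\eta)$ by $b$ if $d(y_b,y'_b)\le\theta(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), expansiveness gives $y'\in\phi_{[-\tau,\tau]}(y)\cap\Sigma=\{y\}$. If $N(\eta)$ did not exist, a limit would give two distinct $c_0$-close bi-infinite passages, contrary to (1). The last assertion is uniform continuity over $N(\eta)$ steps.
\end{proof}

In particular, $y\sim^+y'$ implies $\omega(y)=\omega(y')$. The next lemma compares two ways of cutting the same orbit.

\begin{lemma}\label{comp}
Given $R\ge0$ and $\eta>0$, there is $\eta'>0$ with the following property. Let $y,y'$ start $\eta'$-close passages of durations $T,T'$. Suppose that $y$ starts a second passage, of duration $T_1\le T+R$, which stays within $\frac12d(K,\Sigma\setminus K')$ of $K$ and has flight times at most $L+\tau$. Then $y'$ starts a passage $\eta$-close to the second one. Its duration $T_1'$ satisfies $T_1'\le T'$ if $T_1\le T$, and $|(T_1'-T')-(T_1-T)|<\tau$ if $|T_1-T|\le R$.
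\end{lemma}

\begin{proof}
Each visit in the second passage occurs at most $R+2L$ after a visit in the first. By uniform continuity, $y'$ has exactly one visit to $\Sigma$ at nearly the corresponding time, and it takes place at a nearby point. Since visits are at least $2\tau$ apart, this correspondence preserves their order.
\end{proof}

A \emph{symbol} is a pair $(p,t)$ with $p,\phi_t(p)\in K$ and $0<t\le L$. The symbols form a compact set. Fix $c\in(0,c_0/2)$ smaller than $d(K,\Sigma\setminus K')$. We take it so small that, for each symbol, $h_t$ is defined on the closed $c$-ball about $p$ in $\Sigma$, with flight times within $c_0/2$ of $t$.

Given $\delta>0$, choose a finite set of symbols, the \emph{alphabet}, such that each symbol $(x,t')$ has an element $(p,t)$ of the alphabet with $d(x,p)\le\delta$, $d(\phi_{t'}(x),\phi_t(p))\le\delta$ and $|t-t'|<\tau$.

\begin{definition}
A \emph{word} is a sequence $w=(p_k,t_k)$ in the alphabet with $d(\phi_{t_k}(p_k),p_{k+1})\le2\delta$ for all $k$. A sequence $(y_k)$, or the point $y_0$, \emph{follows} $w$ if $y_{k+1}=h_{t_k}(y_k)$ and $d(y_k,p_k)\le c$ for all $k$. It follows $w$ \emph{within $r$} if these distances are at most $r$. We write $Q_w[a,b]$ for the compact space of sequences that follow $w$ on $[a,b]$.
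\end{definition}

Sequences that follow the same word are $c_0$-close passages. Every point of $K$ follows a bi-infinite word within $\delta$. Put $N=N(c/8)$.

\begin{lemma}\label{middle}
There is $\eps>0$ such that the following holds for all small $\delta\le\eps/2$. If $(y_k)\in Q_w[a,b]$ and $b-a\ge2N$, then $d(y_k,p_k)\le c/4$ on $[a+N,b-N]$. The same bound holds on $[a,a+N]$ if $d(y_a,p_a)\le3\eps$, and on $[b-N,b]$ if $d(y_b,p_b)\le3\eps$.
\end{lemma}

\begin{proof}
For small $\delta$, the sequence through $p_k$ follows $w$ on $[k-N,k+N]$, so Lemma \ref{exp} applies. The bounds at the ends follow from uniform continuity.
\end{proof}

We also require the $\delta$-neighborhood of $K_0$ in $\Sigma$ to lie in $K$. Two more upper bounds for $\delta$ appear in Lemma \ref{metric}. None of these bounds involves the alphabet, so we regard $\delta$ and the alphabet as fixed. We use the same $\delta$ for the reversed flow.

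\begin{lemma}\label{dimu}
\begin{enumerate}
\item The points that follow a given word indexed by $(-\infty,0]$ form a compact set of dimension at most $u$. For a word indexed by $[0,\infty)$, the bound is $s$.
\item There is a compact $D\subset K$ with $\diam D\le\delta$, $\dim D=u$ and $y\sim^-y'$ for all $y,y'\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $r>0$, Lemma \ref{exp} shows that for large $k$ the map $y_0\mapsto y_{-k}$ embeds this set in a local unstable set of size $r$. The other case is symmetric.

(2) Take a transverse set of dimension $u$ in a very small local unstable set of some $x$. Flow $x$ into $K_0$ and project the set to $\Sigma$. The projection is locally injective, so it preserves the dimension. The projected points have backward passages close to the passage formed by the visits of $x$ to $K$.
\end{proof}

\section{Unstable Dimension and Long Orbit Segments}\label{SecDim}

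Let $O\subset K$ be compact, with $\diam O\le\delta$. An \emph{$O$-word} is the restriction to some $[0,b]$, $b\ge2N$, of a bi-infinite word that a point of $O$ follows within $\delta$. For such a word $w$, let $O_w$ be the set of points of $O$ that follow $w$. For $y\in O_w$, let $e_w(y)=y_b$ be the end point and $T_w(y)$ the duration of its passage. Put
\[
O_w(r)=\{y\in O_w: d(e_w(y),p_b)\le r\}.
\]
By Lemma \ref{middle}, the points of $O_w(3\eps)$ follow $w$ within $c/4$.

The next result is the key to the paper. Its point is that $m$ does not depend on $\ell$.

\begin{theorem}\label{key}
There is $m\ge4N$ with the following property. For every $O$ as above and every $\ell\ge m$, there are a finite simplicial complex $\Delta$ of dimension at most $u$ and a continuous map $\kappa\colon O\to\Delta$ such that each open simplex $\sigma$ has an $O$-word $w$ on $[0,b]$, $b\ge\ell$, satisfying:
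\begin{enumerate}
\item $\kappa^{-1}(\sigma)\subset O_w(\eps)$.
\item Suppose $\dim\sigma=u$, and let $q_\sigma\colon\Delta\to S^u$ collapse the complement of $\sigma$ to the base point. There is a continuous $G\colon Q_w[b-m,b]\to S^u$, equal to the base point where $d(y_b,p_b)\ge2\eps$, with $G(y_{b-m},\dots,y_b)=q_\sigma(\kappa(y))$ for all $y\in O_w$.
\end{enumerate}
\end{theorem}

The inequality in Theorem \ref{crit} follows at once.

\begin{corollary}\label{ineq}
$s+u\ge n$.
\end{corollary}

\begin{proof}
Let $\kappa^-\colon O\to\Delta^-$ be given by Theorem \ref{key} for the reversed flow. Two points in a fiber of $(\kappa^-,\kappa)$ have $c_0$-close passages on $[-\ell,\ell]$. Thus $O$ maps to complexes of dimension at most $s+u$ with arbitrarily small fibers, and $\dim O\le s+u$. Finitely many such sets $O$ cover $K$.
\end{proof}

In the rest of this section, a map is called \emph{uniform} if it has a modulus of continuity that is independent of $O$, $\ell$ and the words involved.

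We first need a substitute for the Bowen metric. Nearby orbits may drift apart in time without bound, so we cannot stop them all at a common time. We use a stopping rule instead.

\begin{lemma}\label{metric}
For $\ell\ge2N$, there are a compatible metric $\rho$ on $O$ and $O$-words $w(y)$, $y\in O$, of length at least $\ell$, such that:
\begin{enumerate}
\item the closed $\rho$-ball of radius $\eps/2$ about $y$ lies in $O_{w(y)}(\eps)$;
\item for $w=w(y)$, the map $e_w\colon(O_w(2\eps),\rho)\to(K',d)$ and its inverse are uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=2L\ell$. For each $y\in O$, choose a bi-infinite word that $y$ follows within $\delta$. Let $w(y)$ be its shortest restriction to an interval $[0,b]$ such that \emph{every} point of $O$ following it has duration at least $T$. Then $\ell\le b\le T/\tau+1$, so these words form a finite set $\mathcal W$.

Let $\eta$ be the constant $\eta'$ of Lemma \ref{comp} for the data $(0,c/2)$. Put $R=2L(N(\eta)+1)$, and require $\delta\le\theta(\eta)$. We claim that
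\begin{equation}\label{sync}
|T_v(z)-T_w(z)|\le R\quad\text{for } v,w\in\mathcal W \text{ and } z\in O_v(3\eps)\cap O_w(3\eps).
\end{equation}
Suppose that $T_v(z)>T_w(z)+R$, with $v$ indexed by $[0,b']$. By minimality, some $y\in O$ follows $v$ on $[0,b'-1]$ with duration less than $T$. The passages of $y$ and $z$ along $v$ are $\eta$-close on $[0,b'-1-N(\eta)]$. This part of the passage of $z$ lasts longer than $T_w(z)$. By Lemma \ref{comp}, $y$ follows $w$ and $T_w(y)<T$. This contradicts $w\in\mathcal W$ and proves \eqref{sync}.

Embed $X$ isometrically in a Banach space. For $w\in\mathcal W$, put
\[
\chi_w(y)=\max\{0,3\eps-d(e_w(y),p_b)\},\qquad \Phi_w(y)=\chi_w(y)\cdot(1,e_w(y))
\]
on $O_w$, and extend both by zero. They are continuous, since $O_w(3\eps)$ lies in the interior of $O_w$ in $O$. Using the maximum norm on the product, define
\[
\rho(y,y')=\max_{w\in\mathcal W}\|\Phi_w(y)-\Phi_w(y')\|.
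\]
As $\chi_{w(y)}(y)\ge5\eps/2$, item (1) holds. On $O_w(2\eps)$ we have $\chi_w\ge\eps$, so $e_w$ is uniformly Lipschitz there. Since $e_w$ is injective, $\rho$ is a metric. It is continuous, hence compatible.

It remains to treat the inverse. Let $\eta'$ be given by Lemma \ref{comp} for $(R,c/2)$, and require $\delta\le\theta(\eta')$. Take $v\in\mathcal W$ and $y,y'\in O_v(2\eps)$ whose end points are at distance at most $\theta(\eta')$. Their passages along $v$ are then $\eta'$-close throughout. Suppose $\chi_w$ is non-zero at one of the two points, say $y$. By \eqref{sync}, the number $t=T_w(y)-T_v(y)$ satisfies $|t|\le R$. By Lemma \ref{comp}, $y'$ follows $w$, and $e_w=h_t\circ e_v$ at both points. Hence $\|\Phi_w(y)-\Phi_w(y')\|$ tends to zero with $d(e_v(y),e_v(y'))$, uniformly in all the data.
\end{proof}

The dimension $u$ enters through the next lemma. For a word $w$ on $(-\infty,b]$, let $Y_w^m\subset K'$ be the set of end points of the sequences in $Q_w[b-m,b]$.

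\begin{lemma}\label{ext}
Given $j\ge u$ and a modulus of continuity $\omega$, there are $m$ and a modulus $\omega'$ such that, for every $w$, each map with modulus $\omega$ from a subset of $Y_w^m$ to $S^j$ extends to a map $Y^m_w\to S^j$ with modulus $\omega'$.
\end{lemma}

\begin{proof}
We may take $b=0$ and $\omega$ concave. Let $\mathcal G$ be the compact family of maps $K'\to[-1,1]^{j+1}$ whose coordinates have modulus $\omega$. By McShane's extension formula, the given map extends to some $G\in\mathcal G$.

For each pair $(G,w)$, the set $\bigcap_mY^m_w$ has dimension at most $j$, by Lemma \ref{dimu}. By (D2) and Tietze's theorem, there is a continuous $G'\colon K'\to\R^{j+1}$ with $\|G-G'\|<1/4$ and no zero on this set. It then has no zero on some $Y^m_w$. The same $G'$ and $m$ work for all nearby pairs. By compactness, one $m$ and finitely many maps $G'$ suffice, with a common positive lower bound for $|G'|$ on the relevant sets $Y_w^m$.

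Choose a Lipschitz $\chi\colon\R\to[0,1]$ equal to $0$ below $1/2$ and to $1$ from $1$ on. The map $\chi(|G|)G+(1-\chi(|G|))G'$ is uniformly bounded away from zero on $Y^m_w$. Its normalization is the required extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We shall apply Lemma \ref{ext} a bounded number of times, with moduli independent of $O$ and $\ell$. We take $m\ge4N$ at least as large as all the resulting integers.

Give $O$ the metric $\rho$, put $r=\eps/5$, and choose a maximal $r$-separated set $\{z_i\}$. Let $V_i$ be the open $2r$-ball about $z_i$. By Lemma \ref{metric}, the centers of the balls containing a given point have uniformly separated images in the compact set $K'$. So the multiplicity of this cover is uniformly bounded. Normalizing the functions $\max\{0,2r-\rho(\cdot,z_i)\}$ gives a uniform map $\kappa$ from $O$ to the nerve, which has bounded dimension. It satisfies
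\begin{equation}\label{support}
\text{the $i$-th coordinate of $\kappa$ vanishes outside $V_i$.}
\end{equation}
To each open simplex $\sigma$ assign the word $w=w(z_i)$ of one of its vertices. Then \eqref{support} implies (1).

Suppose that $\kappa$ is uniform, satisfies \eqref{support}, and takes values in the $j$-skeleton, where $j>u$. For each open $j$-simplex $\sigma$, let $\sigma'$ be the concentric open simplex of half the size. On $\kappa^{-1}(\sigma\setminus\sigma')$, compose $\kappa$ with the radial projection to $\partial\sigma\cong S^{j-1}$. By Lemmas \ref{metric} and \ref{ext}, this extends to a uniform map $\kappa^{-1}(\sigma)\to\partial\sigma$. Use these maps to redefine $\kappa$ on each $\kappa^{-1}(\sigma)$.

The new map satisfies \eqref{support} and takes values in the $(j-1)$-skeleton. It is also uniform. Indeed, outside the sets $\kappa^{-1}(\sigma')$ it is the old map followed by a uniform projection, and $\kappa^{-1}(\sigma)$ contains a neighborhood of $\kappa^{-1}(\sigma')$ of uniform size. After a bounded number of steps we reach a uniform map $\kappa$ into the $u$-skeleton $\Delta$.

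To prove (2), define $G=q_\sigma\circ\kappa\circ e_w^{-1}$ on $e_w(O_w)$, and let $G$ be the base point at the points of $Y^m_w$ at distance at least $2\eps$ from $p_b$. By (1), these definitions agree. If two points of the domain are less than $\eps$ apart, then either both go to the base point or both lie in $e_w(O_w(2\eps))$. So $G$ is uniform, and Lemma \ref{ext} extends it to $Y^m_w\cong Q_w[b-m,b]$.
\end{proof}

\section{The Index Graph and Periodic Orbits}\label{SecGraph}

From now on $X$ is an ENR. So is $\Sigma$, being a retract of an open subset of $X$. For a word $w$ and $b-a\ge2N$, put
\[
P_w[a,b]=\{(y_k)\in Q_w[a,b]: d(y_k,p_k)<c\text{ for all }k\ge a+N\},
\]
and $E[a,b]=H^*_c(P_w[a,b])$. Since holonomies are injective, we identify a sequence with its restrictions and with any one of its points.

By Lemma \ref{middle}, the strict inequalities are automatic for $a+N\le k\le b-N$. Hence $P_w[a-1,b]$ is closed in $P_w[a,b]$, while $P_w[a,b+1]$ is open in it, and their intersection is $P_w[a-1,b+1]$. Restriction and extension by zero therefore give maps
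\[
E[a,b]\to E[a',b']\qquad(a'\le a,\ b'\le b)
\]
that are compatible with composition. Write $E_k=E[k,k+4N]$, and let $I_k$ be the image of $E_{k+N}\to E_k$. This group depends only on the block of $w$ on $[k,k+5N]$, and the map $E_{k+1}\to E_k$ sends $I_{k+1}$ into $I_k$.

\begin{lemma}\label{finite}
The group $I_k$ is finitely generated.
\end{lemma}

\begin{proof}
Put $a=k+N$ and $b=k+5N$. Regard all sets as subsets of $\Sigma$ through the point $y_a$. Consider the compact pairs
\begin{align*}
A&=Q_w[a,b-2N], & B&=A\setminus P_w[a,b],\\
A'&=Q_w[a-N,b-N], & B'&=A'\setminus P_w[a-N,b-N].
\end{align*}
By Lemma \ref{middle}, $A'\subset\Int A$ and $B'\cap Q_w[a,b]=\emptyset$. Thus $B'\subset\Int B$. The map $E_{k+N}\to E_k$ is the restriction $H^*(A,B)\to H^*(A',B')$.

Embed $\Sigma$ as a retract of a Euclidean open set. Small polyhedral neighborhoods of $A'$ and $B'$ retract into $A$ and $B$. So the inclusion of pairs factors through a finite polyhedral pair.
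\end{proof}

\begin{definition}
Take coefficients in $\F_p$. The vertices of the \emph{index graph} $\Gamma$ are the pairs formed by a block on $[0,5N]$ and a non-zero class in its group $I_0$. Each word on $[0,5N+1]$ and each $\xi_1\in I_1$ with non-zero image $\xi_0\in I_0$ give an edge from the vertex of $\xi_0$ to that of $\xi_1$. The \emph{label} of a path is the word formed by the first symbols of its blocks.
\end{definition}

By Lemma \ref{finite}, $\Gamma$ is finite. Let $\gamma$ be a bi-infinite path with label $w$. For $k\ge0$, the map $E_k\to E_{-k}$ is non-zero and factors through $E[-k,k+4N]$. So $Q_w[-k,k]\ne\emptyset$. By compactness and Lemma \ref{exp}, a unique point $\pi(\gamma)$ follows $w$, and it depends continuously on $\gamma$.

Taking the first flight time as roof function, we obtain a semiconjugacy from a suspension flow into $\phi$. For a subgraph $\Gamma_0$, let $\Lambda(\Gamma_0)$ be the image of its suspension. By a \emph{component} of $\Gamma$ we mean a strongly connected component that contains a cycle.

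\begin{proposition}\label{count}
Let $\Gamma_0$ be a component. The flow on $\Lambda(\Gamma_0)$ is transitive, has dense periodic orbits, and satisfies $\lim\frac1T\log\nu(T)=h_{top}$.
\end{proposition}

\begin{proof}
The first two properties pass to factors. The upper bound for the growth rate is \cite[Theorem 5]{BW}.

For the lower bound, fix $a>0$. Choose $a'>0$ with $d(\phi_t(y),y)<a/3$ for $|t|\le3a'$, and a small $\theta<a/3$. Given $x\in\Lambda(\Gamma_0)$ and $T\ge1$, take the part of a path that codes $\phi_{[0,T]}(x)$, with a fixed large number of extra vertices on each side. Close it up in $\Gamma_0$ by a path of bounded length. By Lemma \ref{exp}, we obtain a periodic point $z$ of period at most $(1+\theta)T+O(1)$ and a piecewise linear $g$, with slopes in $[1-\theta,1+\theta]$, such that $d(\phi_t(x),\phi_{g(t)}(z))\le\theta$ on $[0,T]$. We use a single base point $z$ on each periodic orbit, with $g(0)$ between $0$ and the period.

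Record the integer parts of $g(ia'/\theta)/a'$ for $0\le i\le\theta T/a'$. There are $O(T\,5^{\theta T/a'})$ possible records. For two points with the same periodic orbit and the same record, the functions $g$ differ by at most $3a'$, so the points are not $(T,a)$-separated. A $(T,a)$-separated set thus has at most
\[
O(T\,5^{\theta T/a'})\,\nu((1+\theta)T+O(1))
\]
elements. Let $T\to\infty$, then $\theta\to0$, then $a\to0$.
\end{proof}

Fix a component $\Gamma_0$. For a vertex $v$, let $\cR_v\subset K'$ be the compact set of points $\pi(\gamma)$, where $\gamma$ is a path in $\Gamma_0$ with $\gamma_0=v$. We call it a \emph{rectangle}. Write $\gamma=\gamma^-.\gamma^+$ for the splitting into past and future, and define
\[
[\pi(\gamma),\pi(\tilde\gamma)]=\pi(\gamma^-.\tilde\gamma^+).
\]
By Lemma \ref{exp}(1), this is a well-defined map $\cR_v\times\cR_v\to\cR_v$. Its graph is compact, so it is continuous. It identifies $\cR_v$ with the product of a \emph{stable slice} $[\cR_v,x]$ and an \emph{unstable slice} $[x,\cR_v]$. Again by Lemma \ref{exp}(1), the slices are the classes of $\sim^+$ and $\sim^-$ in $\cR_v$.

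\begin{remark}\label{slices}
The holonomy along a path from $v$ to $v'$ embeds a stable slice of $\cR_v$ in one of $\cR_{v'}$. Its inverse embeds an unstable slice of $\cR_{v'}$ in one of $\cR_v$. Also, $\Lambda(\Gamma_0)\cap\Sigma$ is a countable union of holonomy images of compact subsets of rectangles. By Baire's theorem, every non-empty open subset of $X$ contained in $\Lambda(\Gamma_0)$ meets an orbit through the interior, in $\Sigma$, of some rectangle.
\end{remark}

We now connect the graph with Theorem \ref{key}. A point is \emph{$k$-captured} if it follows a word on $[0,\infty)$ whose restriction to $[k,\infty)$ is the label of a path in $\Gamma$. The set of such points is closed.

In the setting of Theorem \ref{key}, let $\sigma$ be an open $u$-simplex with word $w$. Let $\alpha_\sigma\in H^u_c(\kappa^{-1}(\sigma))$ be the pullback of a generator of $H^u_c(\sigma)$. For $0\le k\le\ell-m-N$, put
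\[
W^k_\sigma=O\cap P_w[0,k+4N].
\]
By Lemma \ref{middle}, this set is open in $O$ and contains $\kappa^{-1}(\sigma)$. Let $\alpha^k_\sigma\in H^u_c(W^k_\sigma)$ be the extension of $\alpha_\sigma$ by zero.

\begin{lemma}\label{capture}
\begin{enumerate}
\item The class $\alpha_\sigma^k$ is the restriction of an element of $I_k$.
\item Take coefficients in $\F_p$, and fix $k$ and $V\subset O$. Suppose that for arbitrarily large $\ell$ there is $\sigma$ with $\kappa^{-1}(\sigma)\cap V\ne\emptyset$ and $\alpha^k_\sigma\neq0$. Then $\overline V$ contains a $k$-captured point.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $G$ of Theorem \ref{key} equals the base point outside $P_w[b-m,b]$. So it defines a class in $E[b-m,b]$, whose restriction to $O\cap P_w[0,b]$ is the extension of $\alpha_\sigma$. This class has images $\xi_j\in I_j$ for $k\le j\le b-m-N$. Since restriction and extension commute, $\xi_k$ restricts to $\alpha_\sigma^k$. This proves (1).

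If $\alpha^k_\sigma\ne0$, then all the $\xi_j$ are non-zero and form a path in $\Gamma$. Its length tends to infinity with $\ell$, because $m$ is fixed. A point of $V$ follows $w$. A diagonal limit of these points, words and paths gives (2).
\end{proof}

The last tool of this section is purely topological. For an open $j$-cell $\sigma$, let $[\sigma]$ be a generator of $H^j_c(\sigma)$.

\begin{lemma}\label{cells}
Let $V$ be open in a compact metric space $O$, and let $\xi\in H^j_c(V)$. There is $\eta>0$ with the following property. Let $F\colon O\to Y$ be a continuous map to a finite cell complex of dimension at most $j$, with fibers of diameter less than $\eta$. Let $\mathcal C$ be the set of open $j$-cells whose preimages meet $V$. If an open set $V'$ contains $V$ and these preimages, then in $H^j_c(V')$ the class $\xi$ is a linear combination of the classes $F^*[\sigma]$, $\sigma\in\mathcal C$.
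\end{lemma}

\begin{proof}
The class $\xi\in H^j(O,O\setminus V)$ comes from the nerve of a finite open cover. Let $\eta$ be a Lebesgue number of this cover. Some open cover of $F(O)$ then pulls back to a refinement of it. So $\xi$ is the pullback of a class in $H^j_c(F(O)\cap Y')$, where $Y'=Y\setminus F(O\setminus V)$. As $\dim Y\le j$, this class extends to $Y'$.

The group $H^j_c(Y')$ is generated by the images of the groups $H^j_c(\sigma\cap Y')$, where $\sigma$ ranges over the open $j$-cells. Since $F^{-1}(Y')\subset V$, only cells in $\mathcal C$ contribute to the pullback. Each class on $\sigma\cap Y'$ extends by zero to a multiple of $[\sigma]$.
\end{proof}

\section{Proof of Theorem \ref{crit}}\label{SecB}

The idea is to write the cohomology class of a point in terms of products of a class from the past and a class from the future. A non-zero product keeps the second factor from dying.

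\begin{proof}[Proof of Theorem \ref{crit}]
The inequality is Corollary \ref{ineq}. Suppose that $X$ is a closed manifold and $s+u=n$. We use coefficients in $\F_2$ and show that $X=\Lambda(\Gamma)$.

Put $k=N(\delta/8)$. We claim that every $x\in K_0$ is $k$-captured. Let $O$ and $V'$ be the closed and open balls of radius $\delta/2$ about $x$ in $\Sigma$. Let $V$ be an open neighborhood of $x$ inside the ball of radius $\delta/8$. Since $V'\times(-\tau,\tau)$ is an $(n+1)$-manifold, some $\xi\in H^n_c(V)$ has non-zero image in $H^n_c(V')$.

For large $\ell$, apply Lemma \ref{cells} to the map $(\kappa^-,\kappa)\colon O\to\Delta^-\times\Delta$ of Corollary \ref{ineq}. It gives an $s$-simplex $\sigma^-$ and a $u$-simplex $\sigma$ with the following property. Put $B=(\kappa^-)^{-1}(\sigma^-)$, and let $\beta\in H^s_c(B)$ be the pullback of $[\sigma^-]$. Then $B\cap\kappa^{-1}(\sigma)$ meets $V$, and $\beta\smile\alpha_\sigma$ has non-zero image in $H^n_c(V')$.

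Any two points of $B\cap W^k_\sigma$ have $c_0$-close passages on $[-k,k]$. So this set has diameter at most $\delta/8$, and it lies in $V'$. Therefore the extension of $\beta\smile\alpha_\sigma$ to $V'$ passes through
\[
\beta\smile\alpha^k_\sigma\in H^n_c(B\cap W^k_\sigma).
\]
It follows that $\alpha^k_\sigma\neq0$. By Lemma \ref{capture}, $\overline V$ contains a $k$-captured point. Since $V$ is arbitrarily small and $k$ is fixed, the claim follows.

Now let $z\in X$, and choose $t_i\to\infty$ with $\phi_{-t_i}(z)\in K_0$. From index $k$ on, each of these points follows the label of a path. Shift the indices so that the last point of the passage before $z$ has index $0$. A subsequence of the paths converges to a bi-infinite path $\gamma$ with $z\in\phi_{[0,2L]}(\pi(\gamma))$.
\end{proof}

\section{Proof of Theorem \ref{half}}\label{SecC}

Theorem \ref{half} is a consequence of the following more precise statement.

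\begin{theorem}\label{top}
For some prime $p$, the index graph over $\F_p$ has a component whose unstable slices have dimension $u$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{half}]
Reversing time if necessary, assume $u\ge s$. Then $u\ge n/2$ by Corollary \ref{ineq}. Let $\Gamma_0$ be given by Theorem \ref{top}, and put $\Lambda_0=\Lambda(\Gamma_0)$. By (D3), $\dim\Lambda_0\ge u+1$. Periodic orbits are dense in $\Lambda_0$ by Proposition \ref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
We apply Theorem \ref{key} to the set $O=D$ of Lemma \ref{dimu}. By Lemma \ref{exp}, points of $D$ that follow a long common forward word are uniformly close.

Let $V,V'$ be open in $D$ with $\overline V\subset V'$. Choose $k$ so large that any set $W^k_\sigma$ meeting $V$ lies in $V'$. For $\xi\in H^u_c(V)$ and all large $\ell$, Lemma \ref{cells} gives
\begin{equation}\label{sum}
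\xi=\sum_{\kappa^{-1}(\sigma)\cap V\ne\emptyset}a_\sigma\,\alpha^k_\sigma\qquad\text{in }H^u_c(V').
\end{equation}

\textbf{Step 1: the prime.} There are finitely many words on $[0,k+5N]$. So \eqref{sum} and Lemmas \ref{finite} and \ref{capture} show that $H^u_c(V;\Z)\to H^u_c(V';\Z)$ has finitely generated image.

Suppose that $H^u_c(V;\F_p)=0$ for all $V$ and all $p$. Then every $H^u_c(V;\Z)$ is divisible, so these images vanish. But $H^u_c(V';\Z)$ is the union of these images, and we contradict (D1). Hence there are $p$, $V$, $V'$ and $\xi\in H^u_c(V;\F_p)$ with non-zero image in $H^u_c(V';\F_p)$. We fix them, together with $k$.

\textbf{Step 2: many captured points.} Let $Z$ be the closed set of $k$-captured points of $D$. Suppose that $\xi$ restricts to zero on $V\cap Z$. Then it comes from an open set $V_1$ with $\overline{V_1}\subset V\setminus Z$. Formula \eqref{sum} holds for $V_1$ with the same $k$, and one of its terms is non-zero. Lemma \ref{capture} then gives a point of $Z$ in $\overline{V_1}$, which is absurd. Thus $H^u_c(V\cap Z;\F_p)\ne0$, and $\dim Z=u$.

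\textbf{Step 3: a component.} Every infinite path eventually stays in one component. Given a word on some $[0,j]$ and a vertex $v$, consider the points of $Z$ that follow this word and, from index $j$ on, the label of a path that starts at $v$ and stays in its component. These are countably many closed sets covering $Z$, so one of them has dimension $u$. Let $Z_1$ be its image under $y_0\mapsto y_j$, and let $\Gamma_0$ be the component of $v$.

Any two points of $Z_1$ are related by $\sim^-$. Each $z\in Z_1$ follows the label of a path $\gamma^+$ in $\Gamma_0$ starting at $v$. Fix a past $\gamma^-$ in $\Gamma_0$ ending at $v$. By Lemma \ref{exp}(1), the map $z\mapsto\pi(\gamma^-.\gamma^+)$ is well defined and injective. Its graph is compact, so it embeds $Z_1$ in an unstable slice. By Lemma \ref{dimu} and Remark \ref{slices}, all unstable slices of $\Gamma_0$ have dimension $u$.
\end{proof}

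\section{Proof of Theorem \ref{low}}\label{SecA}

In this section $X$ is a closed connected manifold of dimension $n+1$. We prove the following result, which has no restriction on $n$.

\begin{theorem}\label{general}
Suppose that $\phi$ is non-wandering, and that either $s+u=n$ or $u\ge n-1\ge1$. Then $X=\Lambda(\Gamma_0)$ for a component $\Gamma_0$ of an index graph.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{low} and Corollary \ref{homeo}]
The case of the circle is trivial, and surfaces carry no expansive flow \cite{HS}. So let $2\le n\le4$. By Corollary \ref{ineq}, either $s+u=n$ or
\[
\max\{s,u\}\ge\lceil(n+1)/2\rceil\ge n-1.
\]
Thus Theorem \ref{general} applies to $\phi$ or to its reverse. Items (1) and (2) follow from Proposition \ref{count}. The interior points of rectangles have a local product structure, so (3) follows from Remark \ref{slices}.

For a homeomorphism $f$ of $M$, use its suspension, with $L=1$ and $\Sigma=K_0=M\times\{0\}$. Then $\pi$ is a factor map from an irreducible subshift of finite type onto $f$ or $f^{-1}$. Markov partitions and the rationality of the zeta function follow from \cite{Fr}. The cyclic decomposition of the subshift covers $M$ by finitely many cyclically permuted compact sets, on each of which a power of $f$ has specification. So \cite{Bo} gives the uniqueness of the measure of maximal entropy.
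\end{proof}

The codimension one case rests on the fact that points lying between two nearby unstable slices cannot escape.

\begin{lemma}\label{slab}
Let $n\ge2$, and let $C$ be a compact subset of an unstable slice of a component $\Gamma_0$, with $\dim C\ge n-1$. There is a non-empty open set of points $y\in\Sigma$ such that $\omega(y)=\omega(z)$ for some $z\in C$.
\end{lemma}

\begin{proof}
Passing to a subset, assume $\dim C=n-1$. We use integer coefficients.

\textbf{Step 1: parallel copies of $C$.} Say $C\subset\cR_v$. Let $\beta$ be a cycle at $v$, and put $x_0=\pi(\beta^\infty.\beta^\infty)$. Replacing $C$ by $[x_0,C]$ changes neither its topology nor the $\omega$-limit sets, so assume $C\subset[x_0,\cR_v]$.

Paths ending in $\beta^\infty$ are dense, and $\Lambda(\Gamma_0)$ is not a single orbit. So $\pi(\gamma^-.\beta^\infty)\ne x_0$ for some $\gamma^-$. As holonomies are injective, the points $x_i=\pi(\gamma^-\beta^i.\beta^\infty)$, $i\ge1$, also differ from $x_0$. They lie on the stable slice of $x_0$, hence on other unstable slices. Thus $J(z)=[x_i,z]$ maps $C$ to a set disjoint from $C$. For large $i$, Lemma \ref{exp} shows that $z$ and $J(z)$ start forward passages that are as close as we wish, uniformly in $z$.

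By (D1), there are open sets $V\subset\overline V\subset V'$ in $C$ and a class $\alpha\in H^{n-1}_c(V)$ that is non-zero in $H^{n-1}_c(V')$. Fix a small $r<c/8$ with $2r<d(V,C\setminus V')$. We next choose $\eta<r/2$, and then $i$.

\textbf{Step 2: an a priori bound.} Let $y\in\Sigma$ satisfy $d(y,V)<\eta$. Let $y_0=y$, and let $y_1,y_2,\dots$ be its later visits to $K$. Let $f_k$ be the composition of the first $k$ holonomies along this passage, and put
\[
A_k=\{z\in C: d(f_j(z),y_j)<r\text{ for }0\le j\le k\}.
\]
We claim that for small $\eta$, independent of $y$ and $k$,
\begin{equation}\label{apriori}
\{z\in A_k:d(f_k(z),y_k)\le\eta\}\ \text{ is a compact subset of }A_{k+1}.
\end{equation}
Let $z$ be in the closure of this set. By Lemma \ref{exp}(2), it is enough to show that $d(z,y)$ tends to zero with $\eta$, uniformly. For bounded $k$ this follows from continuity. For large $k$, choose $z^*\in V$ with $d(y,z^*)<\eta$. Then $z\sim^-z^*$, and both points stay near the passage of $y$ for many steps. So $d(z,z^*)$ is small by Lemma \ref{exp}(2). This proves \eqref{apriori}.

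\textbf{Step 3: a conserved class.} Since $\Sigma$ is an ENR, nearby points $x,x'$ of $K'$ are joined by paths $\lambda(x,x',\cdot)$ in $\Sigma$ that depend continuously on $(x,x')$ and are constant when $x=x'$. By Lemma \ref{comp}, for large $i$ the homotopies
\[
H_k(z,t)=\lambda(f_k(z),f_k(J(z)),t),\qquad (z,t)\in A_k\times[0,1],
\]
are defined, and their tracks have diameter much smaller than $\eta$, uniformly in $y$ and $k$. The homotopy $H_0$ does not depend on $y$ and is defined on all of $C\times[0,1]$.

Assume $y\notin C\cup J(C)$. By \eqref{apriori} and the injectivity of $f_k$, the set $H_k^{-1}(y_k)$ is compact and lies in $A_{k+1}\times(0,1)$. Since $\Sigma\times\R$ is a manifold, $H^n(\Sigma,\Sigma\setminus\{y_k\})\cong\Z$. Choose generators that correspond under the holonomies, and pull them back by $H_k$ to classes
\[
\zeta_k\in H^n_c(A_k\times(0,1)).
\]
Let $h$ be the holonomy from $y_k$ to $y_{k+1}$. On $A_{k+1}\times[0,1]$, the maps $h\circ H_k$ and $H_{k+1}$ are homotopic through $\lambda$. This homotopy is stationary at $t=0,1$ and stays within $\eta$ of $f_{k+1}(z)$. By \eqref{apriori}, the preimage of $y_{k+1}$ under it is compact. Hence $\zeta_k$ is the extension by zero of $\zeta_{k+1}$.

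It follows that if $\zeta_0\ne0$, then no $A_k$ is empty. In that case $y\sim^+z$ for some $z\in C$.

\textbf{Step 4: an open set where $\zeta_0\ne0$.} Choose an open set $G\subset\Sigma$ inside the $\eta$-neighborhood of $V$, with $G\cap C=V$ and $G\cap J(C)=\emptyset$. Then $H_0^{-1}(G)\subset V'\times[0,1)$, and $H_0$ gives a proper map of pairs
\[
(H_0^{-1}(G),V\times\{0\})\to(G,V).
\]
Consider the coboundary $\partial\alpha\in H^n_c(G\setminus C)$. By naturality, its pullback, extended by zero to $V'\times(0,1)$, is the image of $\alpha$ under the isomorphism $H^{n-1}_c(V')\to H^n_c(V'\times(0,1))$. So it is non-zero.

The group $H^n_c(G\setminus C)$ is generated by the classes of points. Up to sign, the class of a point depends only on its connected component. Thus, for all $y$ in some component of $G\setminus C$, the class of $y$ has non-zero pullback in $H^n_c(V'\times(0,1))$. Since $A_0\subset V'$, this pullback is the extension of $\zeta_0$. Components of $G\setminus C$ are open, so the proof is complete.
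\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Since $\phi$ is non-wandering, the points that are recurrent in both time directions are dense.

We first find a component $\Gamma_0$ such that $\Lambda_0=\Lambda(\Gamma_0)$ has non-empty interior. If $s+u=n$, then $X=\Lambda(\Gamma)$ by Section \ref{SecB}. Every path eventually stays in a component, so every recurrent point lies in some $\Lambda(\Gamma_0)$. These finitely many closed sets cover $X$, and one of them has interior. If $u\ge n-1\ge1$, take $\Gamma_0$ from Theorem \ref{top}. Lemma \ref{slab} gives an open set of points with $\omega$-limit set in $\Lambda_0$. Its recurrent points lie in $\Lambda_0$, and hence so does the whole set.

Suppose that $\Lambda_0\ne X$, and let $B$ be its boundary. This set is compact, invariant and nowhere dense, and $\dim B\ge n$ by (D4). By the density of recurrent points,
\begin{equation}\label{nobasin}
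\{y\in\Sigma:\omega(y)\subset B\}\ \text{ and }\ \{y\in\Sigma:\alpha(y)\subset B\}\ \text{ have empty interior.}
\end{equation}
Let $s'\le s$ and $u'\le u$ be the stable and unstable dimensions of $\phi|_B$. Corollary \ref{ineq}, applied to $B$, gives
\[
s'+u'\ge n-1.
\]
Every point of $B$ reaches a rectangle of $\Gamma_0$ in bounded time. By the sum theorem and the argument of Lemma \ref{dimu}(2), there are compact sets $C^s,C^u\subset B$ of dimensions $s',u'$, contained in a stable and an unstable slice of rectangles of $\Gamma_0$, respectively.

\textbf{Case 1:} $u\ge n-1\ge1$. If $u'\ge n-1$, then Lemma \ref{slab} applied to $C^u$ contradicts \eqref{nobasin}. Otherwise $s'\ge1$. Say $C^s\subset\cR_v$. The set $[C^s,\cR_v]$ is the product of $C^s$ with an unstable slice, so it has dimension at least $n$ by (D3). By (D3) and (D4), it has interior in $\Sigma$. Its points have $\alpha$-limit set in $B$, which again contradicts \eqref{nobasin}.

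\textbf{Case 2:} $s+u=n$. Then $u'=u$ or $s'=s$. The two arguments are symmetric, so assume $u'=u$. By Remark \ref{slices}, some rectangle contains an open subset $S\times U$ of $\Sigma$. We take it small enough that its flow box is orientable. As $\dim S\le s$ and $\dim U\le u$, the K\"unneth formula gives
\[
H^s_c(S;\Z)\otimes H^u_c(U;\Z)=H^n_c(S\times U;\Z),
\]
which is free and non-zero. So $H^s_c(S;\Z)$ has a non-zero homomorphism to $\Z$, and therefore a direct summand $\Z$. By (D1) and the K\"unneth formula, $\dim(S\times C^u)=n$.

Say $C^u\subset\cR_v$. By Remark \ref{slices}, the stable slices of $\cR_v$ contain copies of $S$. Hence $[\cR_v,C^u]$ has dimension $n$, and it has interior in $\Sigma$. Its points have $\omega$-limit set in $B$, contrary to \eqref{nobasin}.
\end{proof}

\section{Proof of Theorem \ref{plug}}\label{SecD}

We insert a subshift in a tube of wandering orbits. The insertion leaves a hyperbolic factor of the tube untouched, and this is what preserves expansiveness.

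\begin{proof}[Proof of Theorem \ref{plug}]
By Theorem \ref{thmAR}, it is enough to realize the suspension of a subshift $Y$.

\textbf{The insertion.} Using a horseshoe, regard $Y$ as an invariant set of a diffeomorphism $H_1$ of $\R^2$, joined to the identity by a compactly supported smooth isotopy $H_t$. Choose smooth compactly supported functions $\chi\colon\R^2\to[0,1]$ and $\zeta\colon\R\to[0,1]$ with $\chi^{-1}(1)=Y$, $\zeta^{-1}(1)=\{0\}$ and $|\zeta'|<1$. For $\mu\in[0,1]$, define a diffeomorphism of $\R^2\times\R$ by
\[
g_\mu(w,z)=(H_{\mu\zeta(z')}(w),z'),\qquad z'=z+1-\mu\chi(w)\zeta(z).
\]
It is the unit translation in $z$ when $\mu=0$, and also outside a fixed compact set $C_0$. It increases $z$ strictly, except on $Y\times\{0\}$ when $\mu=1$. Consequently, the bounded orbits of $g_1$ are exactly those in $Y\times\{0\}$.

\textbf{The tube.} Let $f\colon M\to M$ be the expansive diffeomorphism of a closed $3$-manifold constructed in \cite{FR}. Its non-wandering set consists of a hyperbolic attractor and a hyperbolic repeller. On their complement $\mathcal O\cong S^2\times\R$, the stable and unstable manifolds are curves that are nowhere tangent. Replacing $f$ by $f^2$, assume that it preserves orientations of $\mathcal O$ and of both line fields.

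Put $F=f\times f\times f$. It acts freely and properly on $\mathcal O^3$. The quotient is an orientable $9$-manifold, on which the stable and unstable bundles $E^s,E^u$ are trivial of rank three and independent. Choose an embedded loop in the quotient whose lift joins a point to its $F$-image. Adding small fast helices in directions complementary to $E^s\oplus E^u$, we may assume that it is nowhere tangent to this sum. Frame its normal bundle smoothly, with the first six vectors close to frames of $E^s$ and $E^u$.

A tubular neighborhood lifts to an open invariant tube $\mathcal T$ with coordinates $(a,b,w,z)$, where $a,b$ lie in a ball of $\R^3$, $w\in\R^2$, and $F$ adds $1$ to $z$. Put $x=(x^s,x^u)=(2^{-z}a,2^zb)$. Then
\[
F(x^s,x^u,w,z)=(x^s/2,\,2x^u,\,w,\,z+1).
\]
For two points of $\mathcal T$, let $q=|\Delta x^u|^2-|\Delta x^s|^2$, where $\Delta$ denotes the difference of their coordinates. Let $C=\{|x|\le r\}\times C_0$. Take the frame accurate enough, rescale $w$, and take $r$ small. Then, near $C\cup F(C)$, the form $|dx^u|^2-|dx^s|^2$ is negative definite on $E^s$ and positive definite on $E^u$. By the stable manifold theorem, distinct points there have $q<0$ if their forward $F$-orbits stay close enough, and $q>0$ if their backward $F$-orbits do.

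Choose a smooth function $\mu(x)\in[0,1]$ supported in $|x|\le r$, with $\mu(0)=1$. Put $G=F$ outside $\mathcal T$, and
\[
G(x^s,x^u,w,z)=(x^s/2,\,2x^u,\,g_{\mu(x)}(w,z))
\]
on $\mathcal T$. This is a smooth diffeomorphism that agrees with $F$ outside $C$ and is isotopic to $F$. A non-wandering point in $\mathcal T$ must have $x=0$, and $z$ cannot increase at it. So the non-wandering set of $G$ meets $\mathcal T$ exactly in the copy $\{0\}\times Y\times\{0\}$ of $Y$.

\textbf{Expansiveness.} Suppose that two distinct $G$-orbits stay very close. Let $\mathcal J$ be the set of times at which one of them is in $C$. Since $F$ is expansive, $\mathcal J\ne\emptyset$. So both orbits lie in $\mathcal T$, and the values $q_k$ along them are non-decreasing.

If $\mathcal J$ has a largest element $k$, then $q_{k+1}<0$. If it has none, then $x^u=0$ on both orbits and $q\le0$ at all times. A smallest element $k'$ would give $q_{k'}>0$, which contradicts both alternatives. So $\mathcal J$ is unbounded below. Then $x^s=0$ on both orbits and $q\ge0$ at all times, so $\mathcal J$ is also unbounded above. Both orbits are therefore bounded orbits of $g_1$, and they lie in the copy of $Y$. This contradicts the expansiveness of $Y$.

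The suspension of $G$ is thus a smooth expansive flow \cite[Theorem 6]{BW} on the mapping torus of $F$, a closed $10$-manifold independent of $Y$. If $Y$ is minimal and infinite, then $\mathcal T$ contains no periodic point, and $G$ has the same periodic points as $F$. Finally, $h_{top}(G)\ge h_{top}(Y)$, and minimal subshifts can have arbitrarily large entropy \cite{Gr}.
\end{proof}

\end{document}
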